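# The André–Pink–Zannier conjecture for all Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in any Shimura variety, the Zariski closure of a subset of a generalised Hecke orbit is a finite union of weakly special subvarieties. This was known for Shimura varieties of abelian type, and in general only under a form of the Tate conjecture. We also extend Faltings' finiteness theorem for isogeny classes to exceptional Shimura varieties.

## 1. Introduction

Let $(G,X)$ be a Shimura datum, $\mathsf K\subset G(\mathbb A_f)$ a compact open subgroup, and $x_0\in X$ a point with Mumford–Tate group $M$. The *generalised Hecke orbit* of $x_0$ [RY1] is
$$\mathcal H(x_0)=\{[\phi x_0,g]:\ \phi\in\mathrm{Hom}_{\mathbb Q}(M,G),\ \phi x_0\in X,\ g\in G(\mathbb A_f)\}\subset \mathrm{Sh}_{\mathsf K}(G,X).$$
It contains the orbits considered by André [An] and Pink [Pi1]. We prove the generalised André–Pink–Zannier conjecture [RY2, Conj. 1.1].

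**Theorem A.** *In every Shimura variety, each irreducible component of the Zariski closure of a subset of $\mathcal H(x_0)$ is weakly special. The same holds in every mixed Shimura variety of Kuga type, that is, with trivial weight $-2$ part.*

**Previous results.** The case of special $x_0$ is due to Edixhoven–Yafaev and Klingler–Yafaev [KY]. Pink [Pi1] treated Galois generic points of $\mathcal A_g$, and Orr [O1] treated curves in $\mathcal A_g$. The best known result is that of Richard and Yafaev [RY2, Thms 1.3, 1.4]. They prove the conjecture for abelian type, and in general assuming their "uniform integral Tate conjecture". The universal abelian scheme is the subject of [Gao2], [Di], [RY3] and the recent preprint [PH].

**What is new.** Theorem A has no hypothesis on the datum or on the point. In particular it covers $E_6$, $E_7$ and the groups of type $D$ that are not of abelian type. We do not prove the Tate conjecture. The proof uses two further results.

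**Theorem B.** *Let $G$ be adjoint, and let $K\subset\mathbb C$ be a finitely generated extension of the reflex field. For every $D$, only finitely many points of $\mathcal H(x_0)$ have degree at most $D$ over $K$.*

**Theorem C.** *Let $Y$ be a geometrically irreducible variety over a finite extension $F$ of $\mathbb Q_\ell$. Let $x,y\in Y(F)$ and $n\ge1$. There is a finite extension $F'/F$ with the following property. For every prime $p\ne\ell$ and every $\mathbb F_p$-local system of rank $n$ on $Y$ whose fibre at $x$ is unramified, the inertia group of $F'$ acts unipotently on the fibre at $y$.*

**Method.** We follow Gao's approach to André–Oort [Gao]. It combines Ax–Lindemann, a structure theorem for weakly special subvarieties, and the computation of Galois orbits as indices of compact groups. The decisive tool, as in [Gao, Rem. 10.4], is the uniformity of Pila–Wilkie counting in families.

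We take the Hecke point itself as the parameter of the family, and count the Hecke operators that carry it to its own Galois conjugates. Its distance from $x_0$ never has to be estimated. The count bounds the degree of the point, and Theorem B finishes the proof.

Theorem B follows Faltings' argument [Fa], in the motivic form of Kato and Koshikawa [Ko], with the norms of Pila–Shankar–Tsimerman [PST]. That argument needs semistability for all $p$ at once, which Theorem C supplies.

## 2. Setting and quoted results

### 2.1 Orbits

Restricting to those $\phi$ that are $G(\bar{\mathbb Q})$-conjugate to the inclusion gives the *geometric orbit* $\Sigma$ of $x_0$. A generalised Hecke orbit is a finite union of geometric orbits [RY1, Thm 2.4]. Morphisms of Shimura data map geometric orbits into geometric orbits. The preimage of a geometric orbit under an embedding is a finite union of geometric orbits [RY1, §2.2].

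Theorems A and B do not depend on the level. For adjoint $G$, put $\mathfrak g=\operatorname{Lie}G$ and $n=\dim\mathfrak g$. Fix a lattice $\mathfrak g_{\mathbb Z}$ that is a sum of lattices in the simple factors. Let $\mathsf K$ consist of the elements that preserve $\mathfrak g_{\hat{\mathbb Z}}$ and are trivial modulo 3.

Let $K$ be a finitely generated field of definition of $[x_0,1]\in \mathrm{Sh}_{\mathsf K\cap M(\mathbb A_f)}(M,M(\mathbb R)x_0)$. Call $x_0$ *algebraic* if $K$ can be taken to be a number field. Canonical models give a representation $\rho:G_K\to M(\mathbb A_f)\cap\mathsf K$ with
$$\sigma[\phi x_0,g]=[\phi x_0,\phi(\rho(\sigma))g]\tag{1}$$
(see [RY1, §3]). Let $U\subset \mathrm{GL}_n(\hat{\mathbb Z})$ be its image, acting on $\mathfrak g_{\hat{\mathbb Z}}$. A subscript $p$ denotes the projection to $\mathrm{GL}_n(\mathbb Z_p)$.

Let $s=[\phi x_0,g]\in\Sigma$. The $M$-modules $\mathrm{Ad}\circ\phi$ and $\mathfrak g$ are isomorphic over $\bar{\mathbb Q}$, hence over $\mathbb Q$. Choose an isomorphism $\iota_\phi$ and put $L_s=\iota_\phi(g\,\mathfrak g_{\hat{\mathbb Z}})$.

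**Lemma 2.1.** *An element $\sigma\in G_K$ fixes $s$ if and only if $\phi(\rho(\sigma))\in g\mathsf Kg^{-1}$.*

*Proof.* Sufficiency is (1). If $\sigma s=s$, then $\phi(\rho(\sigma))=zk$ with $k\in g\mathsf Kg^{-1}$ and $z\in G(\mathbb Q)$ fixing $\phi x_0$. Since $z$ centralises $\phi(M)$, the three elements commute. So the eigenvalues of $z$ are units at every prime and are $\equiv1\bmod 3$. As $z$ fixes a point of $X$, it is semisimple with eigenvalues of absolute value 1. By Kronecker's theorem they are roots of unity, so $z=1$. ∎

### 2.2 Functional transcendence and counting

Let $u:X^+\to S$ uniformise a connected pure or mixed Shimura variety, and let $Z\subset S$ be irreducible.

**(G1)** ([KUY]; [Gao, Thm 1.2, §§10.1, 13.2].) The map $u$ is definable in $\mathbb R_{\mathrm{an,exp}}$ on a fundamental set $\mathcal F$ built from Siegel sets. Every positive-dimensional semialgebraic subset of $u^{-1}(Z)$ meets the preimage of a positive-dimensional weakly special subvariety of $Z$.

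**(G2)** ([Gao, Thm 12.2], extending a theorem of Ullmo.) If $Z$ is Hodge generic, it is the preimage of a subvariety $Z'$ under the quotient by a normal subgroup, where the positive-dimensional weakly special subvarieties of $Z'$ are not Zariski dense in $Z'$.

**(G3)** ([Pila, Thm 3.6].) Given a definable family and $\varepsilon>0$, the rational points of height at most $T$ in any fibre lie in at most $cT^\varepsilon$ blocks contained in that fibre. The constant $c$ is independent of the fibre. A block is connected and locally semialgebraic.

**(G4)** ([O2, Thm 1.1].) In the pure case, fix a faithful representation of $G$. Any $q\in G(\mathbb Q)$ with $q\mathcal F\cap\mathcal F\ne\emptyset$ has height polynomially bounded in its determinant and denominators.

### 2.3 The adjoint local systems

Each simple factor $G_j$ of an adjoint group embeds in $\mathrm{Res}_{F/\mathbb Q}(G_j)_F$, for $F$ real quadratic. This induces a finite morphism of Shimura varieties. For suitable $F$ the larger group is $\mathbb Q$-simple of real rank at least 2. In this subsection $G$ is such a group.

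Let $S$ be a geometrically connected component and $\bar S$ a smooth projective toroidal compactification. The representation $\mathfrak g$ defines $\mathbb Z_p$-local systems $\mathbb V_p$, and a filtered bundle $\mathcal V$ with graded pieces in degrees $-1,0,1$. By (1) and Lemma 2.1, $\mathbb V_{p,s}\cong L_{s,p}$ as $G_{K(s)}$-modules.

There are a number field $E$, a finite set $B$ of primes, and a smooth model $\mathcal S$ over $\mathcal O_E[1/B]$ with geometrically connected fibres, such that the following hold.

**(Q1)** Each $\mathbb V_p$ extends to $\mathcal S[1/p]$. At each closed point, the characteristic polynomial of Frobenius is rational and independent of $p$ [KP, Thm 1.3]. Its roots have absolute value 1. Indeed, for one fixed $p$, the simple factors of $\mathfrak g_{\bar{\mathbb Q}_p}$ give local systems with trivial determinant that remain irreducible on almost all fibres. These are pure of weight 0 ([La, VII.7], [De]).

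**(Q2)** Let $K\supset E$ be unramified at $v\nmid B$. A point $s\in S(K_v)$ is integral if $\mathbb V_{\ell,s}$ is unramified for all $\ell$ prime to $v$ [BST, Thm 1.3].

**(Q3)** At every $v\mid p$, the local system $\mathbb V_p$ is de Rham, and $D_{\mathrm{dR}}(\mathbb V_p)\cong\mathcal V$ as filtered bundles. This comparison exists for all Shimura data. It is natural in the representation and compatible with Hecke translations and morphisms of data [DLLZ, Thm 5.3.1].

It identifies the graded pieces of the Hodge–Tate filtration with Tate twists of the $\mathrm{gr}^i\mathcal V$. This identification extends over $\bar S$, with the canonical extension of $\mathcal V$ ([DLLZ, §5.2], [BP, §4.4.38]). Fix a generator of $\mathbb Z_p(1)$. By quasi-compactness, the norm that $\mathbb V_{p,s}$ induces on $\mathrm{gr}^i\mathcal V_s\otimes\mathbb C_p$ is comparable to a model norm on the canonical extension, uniformly in $s$. See also [PST, §4].

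**(Q4)** For $v\mid p\notin B$, a Tate twist of $\mathbb V_p$ comes from a Fontaine–Laffaille module on the $v$-adic completion of $\mathcal S$ ([PST, Thm 7.1], based on Esnault–Groechenig). This is compatible with fibres and with $D_{\mathrm{dR}}$ [PST, §2].

**(Q5)** The filtered bundles attached to rational representations have canonical models. Their Galois conjugates are the bundles attached to the conjugate representations of the conjugate data. Both statements are functorial in the datum and in the representation, and Hecke equivariant [Mi, Ch. III, §§4–6].

### 2.4 Fontaine–Laffaille theory

Work over an absolutely unramified base. Say that a finite $\mathbb Z_p$-representation $W$ has *range $w$* if it is a subquotient of a lattice in a crystalline representation with weights in $[-w,w]$. For $p>2w+2$, [FL] attaches to $W$ a filtered module $\mathbf M(W)$ with these properties.

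- Each functor $\mathrm{gr}^i\mathbf M$ is exact.
- The characters of inertia in $W^{ss}$ are products of fundamental characters with exponents in $[-w,w]$.
- If all these characters are trivial, then $\mathbf M(W)$ is concentrated in degree 0 and $W$ is unramified.
- If $pW=0$, inertia acts on $\det W$ by $\chi_{\rm cyc}^{-t}$, where $t=\sum_i i\dim\mathrm{gr}^i\mathbf M(W)$.

## 3. Uniform semistability

In this section $|\ell|=1/\ell$, and "bounded" means bounded independently of $p$ and of the local system.

**Lemma 3.1.** *Let $\mathcal D\subset\mathrm{GL}_n(\mathbb F_p)$ have a normal $\ell$-subgroup $P$, with $\ell\neq p$. There are $\mathcal D''\lhd\mathcal D'\lhd\mathcal D$ such that $[\mathcal D:\mathcal D']$ divides $n!$, the quotient $\mathcal D'/\mathcal D''$ is an abelian $\ell$-group, and $|P\cap\mathcal D''|\le(n!)^{2n+1}$.*

*Proof.* The group $P$ is monomial over $\bar{\mathbb F}_p$. So the subgroup $P_0$ generated by $n!$-th powers is diagonal, has index at most $(n!)^{n+1}$ in $P$, and is normal in $\mathcal D$. Let $\mathcal D'$ be the subgroup preserving each common eigenspace of $P_0$. Let $\mathcal D''$ be the common kernel of the $\ell$-primary parts of the determinants on these eigenspaces. Then $P_0\cap\mathcal D''$ is diagonal and killed by $n!$. ∎

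The next result is a uniform version of Kisin's local constancy theorem [Ki]. The use of the cyclotomic twist is inspired by Liu–Zhu [LZ].

**Proposition 3.2.** *There is $r=r(F,n)>0$ such that, for $p\neq\ell$, every $\mathrm{GL}_n(\mathbb F_p)$-torsor on the closed unit disc over $F$ is constant on $\{|t|\le r\}$.*

*Proof.* Let $\mathcal K$ be the completion of $F(t)$ for the Gauss norm. The derivation $\partial=d/dt$ extends to each finite extension of $\mathcal K$. Write $\|\partial\|$ for its operator norm there. We use two facts.

(a) *In a Galois extension with wild inertia of order $w$, the norm $\|\partial\|$ grows by a factor at most $w$.*

Such an extension is a tower of an unramified step, a tame totally ramified step, and steps of degree $\ell$. Each step has an orthogonal basis $1,z,\dots,z^{m-1}$. Let $f=\sum a_iT^i$ be the minimal polynomial of $z$. Then $|a_iz^i|\le|z|^m$ and $|f'(z)|\ge|m||z|^{m-1}$. Since $\partial z=-\sum(\partial a_i)z^i/f'(z)$, the norm grows by at most $|m|^{-1}$. In the unramified step $z$ and $f'(z)$ are units, so it does not grow.

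(b) *If $|\partial^jh|=O_h(C^j)$ for every $h$ in the field, then $\|\partial\|\le\ell^2C$.*

The Taylor map $h\mapsto\sum(\partial^jh)T^j/j!$ is a ring homomorphism into series convergent for $|T|\le(\ell^2C)^{-1}$. A nonzero $h$ maps to a unit, and the constant term of a unit dominates its linear term.

Let $\mathcal K^*/\mathcal K$ be the extension cut out by the torsor. We claim that $\|\partial\|$ is bounded on $\mathcal K^*$. Lemma 3.1, applied to wild inertia, gives fields $\mathcal K\subset\mathcal K'\subset\mathcal K''\subset\mathcal K^*$. By (a) it suffices to treat $\mathcal K''$.

Let $\ell^k$ be the exponent of $\mathcal K''/\mathcal K'$, and let a subscript $k$ denote adjoining $\mu_{\ell^k}$. We have $\|\partial\|=1$ on $\mathcal K_k$, so $\|\partial\|\le n!$ on $\mathcal K'_k$. The field $\mathcal K''_k$ is spanned over $\mathcal K'_k$ by eigenvectors $h$ of $\mathrm{Gal}(\mathcal K''_k/\mathcal K'_k)$. By (b) it suffices to bound $a=\partial h/h\in\mathcal K'_k$.

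Let $\chi$ be the $\ell$-adic cyclotomic character, and let $\tau\in G_{\mathcal K'}$. Since $\mathcal K''_k/\mathcal K'$ is abelian, $\tau h/h^e\in\mathcal K'_k$ for every integer $e\equiv\chi(\tau)\bmod\ell^k$. Taking logarithmic derivatives and letting $e\to\chi(\tau)$ gives
$$|\tau a-\chi(\tau)a|\le n!.$$
The conjugates of $a$ over $\mathcal K$ satisfy the same inequality, because $\mathcal K'/\mathcal K$ is Galois.

Suppose $\epsilon=n!/|a|<1$. Put $m=[\mathcal K'_k:\mathcal K_k]\le n!$, and let $b\in\mathcal K_k$ be the norm of $a$. Then $|\tau b-\chi(\tau)^mb|\le\epsilon|b|$. An orthonormal basis of $\mathcal K$ over $F$ is also one of $\mathcal K_k$ over $F_k$. A largest coordinate $\beta\in F_k$ of $b$ therefore satisfies
$$|\tau\beta-\chi(\tau)^m\beta|\le\epsilon|\beta|.$$

Fix an $n!$-th power $\gamma\neq1$ close to 1 in $\mathrm{Gal}(F(\mu_{\ell^\infty})/F)$. It lifts to $G_{\mathcal K'}$. By Tate [Ta, §3.1, Prop. 7(c)], the operator $\gamma-\chi(\gamma)^m$ has a continuous inverse on the completion of $F(\mu_{\ell^\infty})$. So $\epsilon$ is bounded below, which proves the claim.

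Let $A$ be the affinoid algebra of the torsor. Its supremum norm is attained above the Gauss point, so $\partial$ has bounded norm on $A$. For a uniform $r$, the map $h\mapsto\sum(\partial^jh)|_{t=0}\,t^j/j!$ is then an equivariant $F\langle t\rangle$-algebra homomorphism $A\to(A/t)\langle t/r\rangle$. A morphism of torsors is an isomorphism. ∎

*Proof of Theorem C.* After enlarging $F$ and pulling back, we may assume that $Y$ is a smooth geometrically connected curve. By Proposition 3.2, all our local systems are constant and unramified on one disc around $x$.

Choose a regular projective model $\mathfrak Y$ of the compactified curve in which the Gauss point of this disc is a component $C_0$ of the special fibre. Base change to the completed maximal unramified extension. Let $C_0,\dots,C_k$ be the components of the special fibre.

*The different at $y$ is bounded.* Let $\mathfrak T$ be the normalisation of $\mathfrak Y$ in the connected Galois cover cut out by the local system. It is finite flat over $\mathfrak Y$, say of degree $m$ and discriminant divisor $\Delta$. Its canonical divisor is the pullback of $K_{\mathfrak Y}+\Delta/m$.

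On the minimal resolution $\tilde{\mathfrak T}$, this pullback equals $K_{\tilde{\mathfrak T}}$ plus an effective exceptional divisor. A component $\Gamma$ dominating $C_i$ has $K_{\tilde{\mathfrak T}}\cdot\Gamma=2p_a(\Gamma)-2-\Gamma^2\ge-2$. The projection formula gives
$$(K_{\mathfrak Y}+\Delta/m)\cdot C_i\ge-2.$$

The horizontal part of $\Delta/m$ lies on the boundary of $Y$ and has coefficients in $[0,1)$. So for the vertical part $R$, the numbers $R\cdot C_i$ are bounded below. Their sum with multiplicities is zero, so they are bounded. Now $C_0$ does not occur in $R$, and the intersection form is negative definite on $C_1,\dots,C_k$. Hence $R$ is bounded.

Pulling back $\Delta$ along the section $y$ bounds the valuation of the different of the extension $L/F$ cut out by the fibre at $y$.

*Wild inertia is bounded.* Let $P\subset I\subset\mathrm{Gal}(L/F)$ be the wild inertia and inertia groups. Lemma 3.1 gives fields $F\subset L'\subset L''\subset L$. There are finitely many possibilities for $L'$. The abelian extension $L''/L'$ has bounded different, hence bounded conductor. By local class field theory its ramification index is bounded. Thus $|P|$ is bounded.

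*Tame inertia.* Write $I=P\rtimes\langle t\rangle$. A bounded power of $t$ is central in $I$. So for a bounded $c$, the $c$-th powers in $I$ generate a cyclic group of order prime to $\ell$, of bounded index in $I$, and normal in $\mathrm{Gal}(L/F)$. Frobenius acts on it by the $q$-th power, where $q$ is the size of the residue field. Its eigenvalues are therefore killed by $q^{n!}-1$.

So $I$ has a unipotent subgroup of bounded index that is normal in $\mathrm{Gal}(L/F)$. Its fixed field has bounded ramification index, and so becomes unramified over an extension of $F$ of bounded degree. Take $F'$ to be the compositum of the finitely many such extensions. ∎

**Corollary 3.3.** *If $x_0$ is algebraic, then after enlarging $K$ and $B$ the following holds.*

**(P)** *For $v\nmid p$, the group $\rho_p(I_v)$ is pro-$p$, and it is trivial if $v\nmid B$. For $v\mid p\notin B$, the field $K_v$ is absolutely unramified and $\rho_p$ is crystalline at $v$ with weights in $[-1,1]$.*

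*Proof.* Reduce to the situation of §2.3. Outside $B$, use (Q1) and (Q4). Let $v\mid\ell\in B$, and choose a special point $x\in S$. By the reciprocity law, one open subgroup of $I_v$ acts trivially on $\mathbb V_{p,x}$ for all $p\ne\ell$. Apply Theorem C to the $\mathbb V_p/p$ and $y=[x_0,1]$. Finally, choose a finite extension of $K$ whose completions above $B$ contain the resulting local fields, and add its ramified primes to $B$. ∎

From now on $B$ contains all primes $p\le10n^2$.

## 4. Galois conjugates are close to each other

Call a compact group $U\subset\mathrm{GL}_n(\hat{\mathbb Z})$ *moderate* if there are $C,\kappa$ with the following property. For every open subgroup $H$ there is an integer $N$ with
$$1\le N\le C[U:H]^\kappa,\qquad N\,U_p\subset\mathbb Z_p[H_p]\ \text{ for all }p.$$
Here $\mathbb Z_p[\,\cdot\,]$ denotes the generated subalgebra of matrices. Open subgroups of a moderate group are moderate.

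**Lemma 4.1.** *Suppose that all eigenvalues $\lambda$ of $a\in\mathrm{GL}_n(\mathbb Z_p)$ satisfy $v_p(\lambda-1)>1/(p-1)$. If $e$ is a power of $p$, then $(pe)^na\in\mathbb Z_p[a^e]$.*

The hypothesis holds if $a\equiv1\bmod p^2$. It also holds if $a$ is a pro-$p$ element and $p>n+1$.

*Proof.* Choose $\varpi\in\bar{\mathbb Q}_p$ of valuation $v_p(e)+1/(p-1)$, and let $\mathcal O$ be the ring of integers of $\mathbb Q_p(\varpi)$. The eigenvalues of $b=(a^e-1)/\varpi$ have positive valuation. The binomial series $(1+\varpi T)^{1/e}$ lies in $\mathcal O[[T]]$, and its value at $b$ is $a$. By Cayley–Hamilton, $a\in\sum_{j<n}\mathcal O b^j$. Hence $(pe)^na\in\mathcal O[a^e]\cap M_n(\mathbb Q_p)=\mathbb Z_p[a^e]$. ∎

**Lemma 4.2.** *Let $p>10n^2$. Let $J\subset\mathrm{GL}_n(\mathbb Z_p)$ be the image of inertia in a crystalline representation with weights in $[-1,1]$, over an absolutely unramified base. Let $J^+$ be the image of wild inertia.*

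1. *If $J'\subset J$ has index $e<(p-1)/2$, then $J\subset\mathbb Z_p[J']$.*
2. *We have $p^{n^2}J\subset\mathbb Z_p[J^+]$.*

*Proof.* Write $J=J^+\rtimes\langle t\rangle$, with $t$ of finite order prime to $p$.

(1) Since $e<p$, the group $J'$ contains $J^+$ and $t^e$. A ratio of two eigenvalues of $t$ has the form $\zeta^{\sum_{i<f}a_ip^i}$, with $\zeta$ of order $p^f-1$ and $|a_i|\le2$. As $|e\sum a_ip^i|<p^f-1$, distinct eigenvalues have distinct $e$-th powers. These remain distinct modulo $p$. Lagrange interpolation gives $t\in\mathbb Z_p[t^e]$.

(2) Put $R=\mathbb Z_p[J]$ and $R^+=\mathbb Z_p[J^+]$. Let $0=d_1\le d_2\le\cdots$ be the exponents of the elementary divisors of $R^+\subset R$, allowing $\infty$. There are at most $n^2$ of them. If (2) fails, then $d_{j+1}\ge d_j+2$ for some finite $d_j$.

The image $Q$ of $R\cap p^{-d_j}R^+$ in $R/p^2$ is then a proper free direct summand of rank $j$. It contains 1. It is stable under left multiplication by $J^+$ and under conjugation by $J$.

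Let $J$ act by left multiplication on $\bigwedge^j(R/p^2)$, which has range $n^2$. Let $\delta$ generate $\bigwedge^jQ$. The group $J^+$ acts on $\delta$ by a character $\psi$. This character is invariant under conjugation by $t$, so $J^+$ acts by $\psi$ on every $t^k\delta$.

The space $Q/p$ is not $t$-stable, since otherwise it would be a left ideal containing 1. So $\delta\bmod p$ is not an eigenvector of $t$. Extend scalars to $W(\mathbb F_{p^f})$ so as to diagonalise $t$. Then $\delta$ has two eigencomponents that are nonzero modulo $p$. Each spans a free $J$-stable line.

The ratio of the characters on these two lines is the Teichmüller lift $[\eta]\bmod p^2$ of a nontrivial tame character $\eta$. So $[\eta]\bmod p^2$ has range $2n^2$. In particular, $\eta$ is a product of fundamental characters with exponents $|a_i|\le2n^2$, not all zero.

Let $\lambda$ be the corresponding product of conjugates of the Lubin–Tate character. Then $\lambda[\eta]^{-1}\bmod p^2$ has range $4n^2$ and is trivial modulo $p$. By §2.4 it is trivial on inertia. But its value at the unit $1+px$ is $1+p\sum_{i<f}a_ix^{p^i}$, and this polynomial does not vanish identically on $\mathbb F_{p^f}$. This is a contradiction. ∎

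**Lemma 4.3.** *Suppose that $U=\prod U_p$ and that $U_p\equiv1\bmod p^2$ for $p\in B$. Suppose that for $p\notin B$, the group $U_p$ is topologically generated by pro-$p$ elements and by groups $J$ as in Lemma 4.2. Then $U$ is moderate.*

*Proof.* Put $D_p=[U_p:H_p]$, so that $\prod D_p\le[U:H]$. Let $e_p$ be the largest power of $p$ not exceeding $D_p$. Every pro-$p$ element $a$ has $a^{e_p}\in H_p$, so $(pe_p)^na\in\mathbb Z_p[H_p]$. This deals with $p\in B$.

Let $p\notin B$. If $D_p<(p-1)/2$, then $e_p=1$, and all generators lie in $\mathbb Z_p[H_p]$ by Lemma 4.2(1).

Otherwise $pe_p\le D_p^3$, and by Lemma 4.2(2) every generator lies in $(pe_p)^{-2n^2}\mathbb Z_p[H_p]$. By Nakayama's lemma, words of length at most $n^2$ in the generators span $\mathbb Z_p[U_p]$. So $(pe_p)^{2n^4}U_p\subset\mathbb Z_p[H_p]$. Take $N$ to be the product of these local factors. ∎

**Proposition 4.4.** *If $K$ is a number field and $\rho$ satisfies (P), then $U$ has a moderate open subgroup.*

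*Proof.* By Serre's criterion [Se1, Thm 1], whose hypothesis is the first sentence of (P), we have $U=\prod U_p$ after enlarging $K$ and $B$.

We now argue as in Serre's proof. Divide $U_p$ by the subgroup generated by its pro-$p$ elements and all inertia groups above $p$. The quotient is finite of order prime to $p$. By Jordan's theorem it has an abelian normal subgroup of index bounded in terms of $n$. It corresponds to an extension of $K$ that is unramified at all finite places.

By Hermite's theorem and class field theory, there are finitely many such extensions. They are linearly disjoint for distinct $p$, so almost all are trivial. Add the exceptional primes to $B$. Replace $K$ by the field cut out by the $\rho_p\bmod p^2$ for $p\in B$. This changes neither $U_p$ nor its inertia subgroups for $p\notin B$. Now apply Lemma 4.3. ∎

## 5. Proof of Theorem B for algebraic $x_0$

By §§2.1 and 2.3, we may assume that $G$ is $\mathbb Q$-simple of real rank at least 2, and work in one geometric orbit and one component $S$. The points are algebraic, so we may take $K\supset E$ to be a number field satisfying (P). Let $\Sigma_D$ be the set of these points that have degree at most $D$.

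**Step 1: a common field.** Let $s\in\Sigma_D$, and let $I$ be an inertia group above a prime $p\notin B$ with $p>2D+1$. A subgroup of $I$ of index at most $D$ preserves $L_{s,p}$. By Lemma 4.2(1), so does $I$. Also $\rho_\ell(I)=1$ for $\ell\ne p$. So $I$ fixes $s$.

By Hermite's theorem, there are finitely many fields $K(s)$. Enlarging $K$ and $B$, we may assume that all our points lie in $S(K)$. Put $n_v=[K_v:\mathbb Q_v]$.

**Step 2: subquotients have weight zero.** We consider two kinds of $G_K$-modules $W$:

- (i) subquotients of $\mathfrak g_{\mathbb Q_p}$;
- (ii) for $p\notin B$, subquotients of stable lattices in $\mathfrak g_{\mathbb Q_p}$ that are killed by $p$.

For $v\mid p$, put $t_v(W)=\sum_i i\dim\mathrm{gr}^i$, using $D_{\rm dR}(W)$ in case (i) and $\mathbf M(W)$ in case (ii). Put $m(W)=\sum_{v\mid p}n_vt_v(W)$.

View $\det W$ as an idèle class character, and evaluate it at a rational prime $q\notin B\cup\{p\}$. On inertia at $v\mid p$, it is $\chi_{\rm cyc}^{-t_v(W)}$ up to a character of finite order. On the other inertia groups it has finite order. Hence
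$$\prod_{w\mid q}\det(\mathrm{Frob}_w\mid W)=\zeta\,q^{\pm m(W)}$$
for a root of unity $\zeta$. In case (i), (Q1) gives $m(W)=0$.

In case (ii), (P) and §2.4 show that $\zeta=1$. Fix $q$. By (Q1), the left side is the reduction of one of finitely many algebraic numbers $\alpha$ of absolute value 1, independent of $p$. Also $|m(W)|\le n[K:\mathbb Q]$. The finitely many numbers $\alpha-q^m$ with $0<|m|\le n[K:\mathbb Q]$ are nonzero. So $m(W)=0$ for all large $p$. Enlarge $B$ so that this holds for all $p\notin B$.

**Step 3: the height.** Put $\mathcal L=\det\mathrm{gr}^1\mathcal V\otimes(\det\mathrm{gr}^{-1}\mathcal V)^{-1}\cong\omega_S^{2}$. Its canonical extension is the pullback of an ample bundle on the Baily–Borel compactification [Mu, Prop. 3.4].

At the finite places, use the norms given by an integral model of this extension on a projective model of $\bar S$. Enlarging $B$, we may assume that this model extends $\mathcal S$. At each infinite place, use (Q5) and the metric with $\|a\otimes\bar a^{-1}\|=1$ for nonzero $a\in\det\mathrm{gr}^1$. This metric is invariant, so it has logarithmic singularities [Mu, Thm 3.1].

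For $0\ne\xi\in\mathcal L_s$, put $h(s)=-\sum_vn_v\log\|\xi\|_v$. By [Fa, §3, Lemma 3], subsets of $S(K)$ on which $h$ is bounded are finite. It remains to bound $h$ on $\Sigma_D$.

Fix $s_1\in\Sigma_D$ and let $s\in\Sigma_D$. By Lemma 2.1, $s$ and $s_1$ are the images of a single $K$-point $[x_0,1]$ of a Shimura variety for $M$, under two morphisms composed with Hecke translations. By (Q5), the isomorphisms $\iota_\phi$ induce a $K$-linear filtered isomorphism $\mathcal V_s\cong\mathcal V_{s_1}$. By (Q3), at each $v\mid p$ this is $D_{\rm dR}$ of the identification $L_{s,p}[1/p]=L_{s_1,p}[1/p]$.

Let $\theta:\mathcal L_s\to\mathcal L_{s_1}$ be the induced map. Then
$$h(s)-h(s_1)=\sum_vn_v\log\|\theta\|_v.$$

**Step 4: infinite places.** By (Q5), at each infinite place $\theta$ comes from an isomorphism of real Hodge structures. The metric depends only on the real Hodge structure. So $\|\theta\|_v=1$.

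**Step 5: primes $p\notin B$.** By (Q2), both points are integral at each $v\mid p$. The Fontaine–Laffaille module of (Q4) gives a second integral structure on $\mathcal L$ over the $v$-adic completion of $\mathcal S$. The special fibre is smooth and geometrically connected, so the two structures differ by a constant power of $p$. This constant cancels in $\|\theta\|_v$. We may therefore compute $\|\theta\|_v$ using the Fontaine–Laffaille modules of $L_{s,p}$ and $L_{s_1,p}$.

Join these two lattices by a chain of $G_K$-stable lattices in which consecutive terms are nested, with quotient $W$ killed by $p$. By exactness of $\mathrm{gr}^i\mathbf M$, each link contributes $\pm m(W)\log p$ to $\sum_{v\mid p}n_v\log\|\theta\|_v$. By Step 2, this sum is zero.

**Step 6: primes $p\in B$.** Put $V=\mathfrak g_{\mathbb Q_p}$. For $v\mid p$, let $V_{\mathbb C_p}=\bigoplus_iV_v^{i}$ be the Hodge–Tate decomposition, indexed as $\mathrm{gr}^iD_{\rm dR}$, with projectors $e_{v,i}$.

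The algebra $\mathbb Q_p[U_p]$ is a subrepresentation of $V^n$ under left multiplication. By functoriality its complexification over $\mathbb C_p$ is stable under $e_{v,i}$, so $e_{v,i}\in\mathbb C_p[U_p]$. Hence there is a constant $c$ such that $p^ce_{v,i}$ preserves $\Lambda\otimes\mathcal O_{\mathbb C_p}$ for *every* $G_K$-stable lattice $\Lambda$ in every subquotient $W$ of $V$.

Put $\Lambda^i_v=(\Lambda\otimes\mathcal O_{\mathbb C_p})\cap W^i_v$, and define
$$f_W(\Lambda)=\sum_{v\mid p}n_v\sum_i i\log|\det\Lambda^i_v|,$$
with determinants taken in fixed bases. The lattice induced by $\Lambda$ on the $i$-th graded piece of the Hodge–Tate filtration lies between $\Lambda_v^i$ and $p^{-c}\Lambda_v^i$. So (Q3) gives
$$\sum_{v\mid p}n_v\log\|\theta\|_v=\pm\big(f_V(L_{s,p})-f_V(L_{s_1,p})\big)+O(1).$$

If $0\to\Lambda'\to\Lambda\to\Lambda''\to0$ is exact, then $\Lambda^i_v\to(\Lambda'')^i_v$ has kernel $(\Lambda')^i_v$ and cokernel killed by $p^c$. So, up to $O(1)$, the function $f_V$ is the sum of the $f_W$ over the factors of a fixed Jordan–Hölder series.

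For each factor, $f_W(p\Lambda)=f_W(\Lambda)$, because $m(W)=0$. An irreducible representation has finitely many stable lattices up to scaling. So each $f_W$ is bounded, and hence so is $f_V$.

Steps 4–6 bound $h$ on $\Sigma_D$, which is therefore finite. ∎

## 6. Arbitrary base points

**Proposition 6.1.** *For every $x_0$, the group $U$ has a moderate open subgroup, and Theorem B holds.*

*Proof.* Let $Y$ be the smooth locus of the $\bar{\mathbb Q}$-Zariski closure of $[x_0,1]$ in the Shimura variety of $M$. Let $\tilde Y\ni x_0$ be a connected component of its preimage in $M(\mathbb R)x_0$. Let $\Delta$ be the topological monodromy group of $Y$, and $\mathbf N$ the identity component of its Zariski closure. Then $\mathbf N\lhd M^{\rm der}$ and $\tilde Y\subset\mathbf N(\mathbb R)^+x_0$, by theorems of André and Moonen (see [Gao, Thm 8.1]).

For a number field $k$ of definition of $Y$, we may take $K=k(Y)$. Then $U$ is the image of $\pi_1(Y_k)$. By Serre's form of Hilbert irreducibility [Se2, §10.6], there is an algebraic $x_1\in\tilde Y$ whose Galois image $U'$ has $U'_3$ open in $U_3$. Enlarge $k$ so that the image of $x_1$ in $Y$ is rational. Then $U=\bar\Delta\,U'$, where $\bar\Delta$ is the adelic closure of $\Delta$.

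*Moderation.* The group $\Delta$ is finitely generated, so a subgroup of finite index lifts to the simply connected cover $\tilde{\mathbf N}$. By strong approximation [No, Thm 5.4], the closure of the lift is open in $\tilde{\mathbf N}(\mathbb A_f)$. For almost all $p$, the group $\tilde{\mathbf N}(\mathbb Z_p)$ is generated by pro-$p$ elements. By Lemma 4.3, $\bar\Delta$ has a moderate open subgroup $A$.

By Proposition 4.4, $U'$ has a moderate open subgroup $A'$. The set $AA'$ is open in $U$, so it contains an open subgroup $U''$. For $H\subset U''$, multiply the integers $N$ attached to $H\cap A$ and $H\cap A'$. This shows that $U''$ is moderate.

*Finiteness.* Let $M_1\subset M$ be the Mumford–Tate group of $x_1$. An open subgroup of $U'$ lies in $M_1(\mathbb A_f)$, so $\mathbf N\subset M_1$. Since $x_0\in\mathbf N(\mathbb R)^+x_1$, we get $M_1=M$.

Thus, for either $i=0$ or $i=1$, the equality $[\phi x_i,g]=[\phi'x_i,g']$ means that $\phi'=q\phi q^{-1}$ and $g'\in qg\mathsf K$ for some $q\in G(\mathbb Q)$. So $[\phi x_0,g]\mapsto[\phi x_1,g]$ is a bijection between the geometric orbits. Since $U'\subset U$, Lemma 2.1 shows that it sends points of bounded degree to points of bounded degree. Now apply §5. ∎

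## 7. Proof of Theorem A in the pure case

Let $Z$ be an irreducible subvariety in which points of the orbit are dense. By §2.1, we may pass to one geometric orbit, to the smallest special subvariety containing $Z$, and to the adjoint datum. After a Hecke translation, $Z$ lies in the neutral component.

By (G2), we may pass to a quotient and assume that a nonempty open $Z^\circ\subset Z$ meets no positive-dimensional weakly special subvariety of $Z$. We must show that $Z$ is a point.

Enlarge $K$ so that $Z^\circ$ is defined over $K$ and $U$ is moderate. Let $s\in Z^\circ\cap\Sigma$ have degree $D$ over $K$. Write $s=[x,1]$ with $x=\phi x_0\in\mathcal F$. All constants below are independent of $s$.

The group $H=\rho(G_{K(s)})$ has index at most $D$ in $U$, and $\phi(H)\subset\mathsf K$ by Lemma 2.1. Transport the inclusions $NU_p\subset\mathbb Z_p[H_p]$ through $\iota_\phi$. We find that all elements of $\phi(U)$ have denominator dividing an integer $N\le CD^\kappa$.

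By (1), each conjugate of $s$ is $[x,a]$ with $a\in\phi(U)$. It lies in $Z^\circ$, so it equals $[qx,1]$ for some $q\in G(\mathbb Q)$ with $qx\in\mathcal F$ and $qa\in\mathsf K$. Thus $Nq$ and $Nq^{-1}$ are integral. By (G4), $q$ has height at most $T=C'D^{\kappa'}$.

All these $q$ lie in the fibre at $x$ of the definable family
$$\Xi_x=\{q\in G(\mathbb R):\ qx\in\mathcal F\cap u^{-1}(Z^\circ)\},\qquad x\in\mathcal F.$$
By (G3), they lie in at most $cT^\varepsilon$ blocks of $\Xi_x$, with $c$ independent of $x$. By (G1), $u^{-1}(Z^\circ)$ contains no semialgebraic set of positive dimension. So $q\mapsto qx$ is locally constant, hence constant, on each block.

There are $D$ distinct conjugates, so
$$D\le c\,(C'D^{\kappa'})^\varepsilon.$$
Taking $\varepsilon=1/(2\kappa')$ bounds $D$. By Theorem B, $Z^\circ\cap\Sigma$ is finite. It is dense in $Z$, so $Z$ is a point. ∎

## 8. Proof of Theorem A for Kuga type

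Here the group is $P=V\rtimes G$, and the variety is an abelian scheme over a pure Shimura variety. Keep $x_0$ and $M$ fixed. For every Kuga datum, consider all points $[\phi x_0,g]$ with $\phi:M\to P$. These sets are stable under images, and under preimages by embeddings. So by (G2) we may assume that $Z$ is Hodge generic and has an open subset $Z^\circ$ as in §7. Again we must show that $Z$ is a point.

*A single representation.* Dividing $P$ by its centre changes the variety by a finite covering. So we may assume that $P$ acts faithfully on $\mathsf E=\mathfrak g^{\rm ad}\oplus(V\oplus\mathbb Q)$, where $V\oplus\mathbb Q$ is the affine representation.

By [RY1, Thm 2.4], applied to graphs, we may assume that the pure parts $\bar\phi:M\to G$ are all conjugate over $\bar{\mathbb Q}$. Then the $M$-modules $\mathfrak g^{\rm ad}$ and $V$ do not depend on $\phi$.

The space $Z^1(M,V)$ of algebraic cocycles is finite-dimensional. Let $M$ act on $\tilde V=V\oplus Z^1(M,V)$ by $m(v,c)=(mv+c(m),c)$. For every $\phi$, the $M$-module $\mathsf E$ embeds in $\tilde{\mathsf E}=\mathfrak g^{\rm ad}\oplus\tilde V\oplus\mathbb Q$. Replace $M$ by its image in $\mathrm{GL}(\tilde{\mathsf E})$. Define the levels of $M$ and $P$ by congruences modulo 3 in $\tilde{\mathsf E}$ and $\mathsf E$.

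*Galois action.* Formula (1) holds by Pink's canonical models [Pi2, Ch. 11]. Lemma 2.1 holds with the same proof, because the eigenvalues of $z$ on $V$ have equal absolute values and product $\pm1$.

At an algebraic point, $\tilde V\otimes\mathbb Q_p$ is the Tate module of a 1-motive $[\mathbb Z^r\to A]$, with $A$ an abelian variety. So $\tilde{\mathsf E}$ satisfies (P), by Corollary 3.3 and the semistable reduction theorem. The moderation argument of §6 applies, since Nori's theorem allows $\tilde{\mathbf N}$ to have a unipotent radical. So we may assume that $U$ is moderate on $\tilde{\mathsf E}$. The inclusions $NU_p\subset\mathbb Z_p[H_p]$ restrict to each subrepresentation $\mathsf E$.

*Counting.* Take $\mathcal F=\mathcal F_V\times\mathcal F_G$ with $\mathcal F_V\subset V(\mathbb R)$ bounded. For $q=(v,q_G)$ as in §7, (G4) bounds the height of $q_G$. The relation $(v+q_G\mathcal F_V)\cap\mathcal F_V\ne\emptyset$ then bounds $|v|$, and the denominator of $v$ divides $N$. The count of §7, with Gao's mixed Ax–Lindemann theorem, bounds the degrees of our points in $Z^\circ$. By Theorem B, their images in the pure Shimura variety form a finite set. So $Z$ lies in one fibre.

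*The fibre.* Our points in this fibre can be written $[\phi x_0,1]$, with $\phi x_0$ above one fixed point of $X_G$. They then have the same $\bar\phi$, so $\phi=(c,\bar\phi)$ with $c\in Z^1(M,V)$. The $V(\mathbb R)$-coordinate of $\phi x_0$ is linear in $c$. Hence the points lie in a subgroup of finite rank.

By the Mordell–Lang theorem of Faltings, Vojta and Hindry, $Z$ is a translate of an abelian subvariety. It is therefore weakly special [Gao, Cor. 7.3]. Since $Z^\circ\ne\emptyset$, it is a point. ∎
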